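\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZR}{\mathbb R}
\newcommand{\ZC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\bp}{\mathbf p}
\newcommand{\mm}{\mathbf m}
\newcommand{\cb}{\mathcal B}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cw}{\mathcal W}
\newcommand{\cy}{\mathcal Y}
\newcommand{\cz}{\mathcal Z}
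\newcommand{\Id}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\title[Sharp endpoint restriction estimates]{Sharp endpoint restriction estimates for positively curved hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the extension operator of a positively curved hypersurface $S\subset\ZR^n$ at the critical exponent $p_0=\frac{2n}{n-1}$. Suppose that the second derivatives of $S$ obey a square Dini condition, as they do for the sphere and for every $C^{2,\alpha}$ surface. We prove that $\int_X|E_Sf|^{p_0}\lesssim\log(2+|X|)\|f\|_{p_0}^{p_0}$ for every measurable set $X$, and that the best constant in Stein's restriction inequality is comparable to $(p-p_0)^{-1/p_0}$. Both bounds are sharp for each such surface, in each dimension. For a general $C^2$ surface we obtain the endpoint estimate with an explicit extra factor, which is small enough to give the full range $p>p_0$.
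\end{abstract}

\maketitle

This paper concerns the endpoint of the Fourier restriction problem. We call $S\subset\ZR^n$, $n\ge2$, {\bf positively curved} if it is a compact $C^2$ hypersurface, possibly with boundary, whose second fundamental form is positive definite. Let $\si_S$ be its surface measure, and put
\[
E_Sf(x)=\int_Se^{ix\cdot\xi}f(\xi)\,d\si_S(\xi),\qquad p_0=\frac{2n}{n-1}.
\]
Stein's conjecture \cite{St}, in the form considered by Wang and Wu \cite{WW}, reads as follows.

\begin{conjecture}\label{conj}
If $S$ is positively curved and $p>p_0$, then
\begin{equation}\label{stein}
\|E_Sf\|_{L^p(\ZR^n)}\le C_p\|f\|_{L^p(d\si_S)}.
\end{equation}
\end{conjecture}

The inequality is false at $p=p_0$, and we determine by how much it fails. Cover $S$ by finitely many graphs of $C^2$ functions on open balls, and let $\om_S$ be a concave modulus of continuity for their Hessians. We say that $S$ is {\bf square Dini} if
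\[
\int_0^1\om_S(r)^2\,\frac{dr}r<\infty .
\]
This holds if $S$ is $C^{2,\alpha}$ for some $\alpha>0$, and even if $\om_S(r)\lesssim(\log\frac2r)^{-1/2-\alpha}$.

\begin{theorem}\label{main}
Let $n\ge2$, and let $S\subset\ZR^n$ be positively curved and square Dini. Then for every measurable set $X\subset\ZR^n$ of finite measure,
\begin{equation}\label{main-esti}
\int_X|E_Sf|^{p_0}\le C_S\log(2+|X|)\int_S|f|^{p_0}d\si_S .
\end{equation}
Moreover, for $R\ge2$ and $p_0<p\le p_0+1$,
\begin{equation}\label{two-sided}
\|E_S\|_{L^{p_0}\to L^{p_0}(B_R)}\sim_S(\log R)^{1/p_0},\qquad
\|E_S\|_{L^p\to L^p(\ZR^n)}\sim_S(p-p_0)^{-1/p_0}.
\end{equation}
\end{theorem}

For the sphere in $\ZR^3$, the two norms are comparable to $(\log R)^{1/3}$ and $(p-3)^{-1/3}$. By Knapp's example, no norm $\|f\|_q$ with $q<p_0$ can be used in \eqref{main-esti}.

The estimate \eqref{main-esti} is a special case of a result that requires only the hypotheses of Conjecture \ref{conj}.

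\begin{theorem}\label{main-C2}
Let $n\ge2$ and let $S\subset\ZR^n$ be positively curved. Then for $N\ge2$ and every measurable $X\subset\ZR^n$ with $|X|\le N$,
\begin{equation}\label{C2-esti}
\int_X|E_Sf|^{p_0}\le C_S(\log N)\exp\Big(C_S\int_{1/N}^1\om_S(r)^2\frac{dr}r\Big)\int_S|f|^{p_0}d\si_S .
\end{equation}
Furthermore, $E_S:L^{p_0}(d\si_S)\to L^p(\ZR^n)$ is bounded for all $p>p_0$. In particular, Conjecture \ref{conj} holds.
\end{theorem}

\begin{remark}\rm
The exponential factor in \eqref{C2-esti} is always $N^{o(1)}$. We do not know whether it can be removed for every $C^2$ surface.
\end{remark}

\subsection{Overview}

In the plane, the conjecture and its logarithmic endpoint are classical; see \cite{Fe,Ho,To}. For $n\ge3$, a long line of work based on wave packets, including \cite{Bo,Gu}, led to the theorem of Wang and Wu \cite{WW} that Conjecture \ref{conj} holds for $n=3$ and $p>22/7$. Their proof combines refined decoupling with a two-ends Furstenberg inequality.

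In September 2026, OpenAI \cite{OA1,OA2} obtained the range $p>3$ for smooth positively curved surfaces in $\ZR^3$. A later manuscript \cite{OA3} proves the Euclidean local smoothing conjecture in all dimensions. It yields \eqref{stein} for the sphere and the paraboloid, together with a bound $C_\e R^\e$ for the norm on $L^{p_0}(B_R)$. Building on it, Chung \cite{Ch} reached the scaling line for the sphere. Temur \cite{Te} deduced square function estimates for the light cone and for elliptic quadrics, with loss $(\log R)^{5/p}$ for the cone.

At $p=p_0$, even the restricted weak type estimate fails \cite{BCSS}. Carbery \cite{Ca} observed that sharp endpoint bounds would follow from a conjectural reverse Littlewood--Paley inequality with no loss. To our knowledge, \eqref{main-esti} and the upper bounds in \eqref{two-sided} are new for the sphere in every dimension $n\ge3$.

\subsection{Tools for geometry}

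We estimate $\int W|E_Sf|^2$ for a weight $W\in L^n(\ZR^n)$. In place of an incidence inequality, we attach to $W$ a potential $g\ge0$ on $\ZR^n\times\ZC^n$ whose quaternionic Hessian is nonpositive. It is large near the support of $W$, and a Monge--Amp\`ere energy controls it far away.

The use of the quaternionic Hessian and its determinant in this subject, together with a conserved current built from the wave, is due to OpenAI \cite{OA3}; see the accounts in \cite{XW,Te}. We construct our potential from an obstacle problem, with techniques of Bedford--Taylor \cite{BT}, B\l ocki \cite{Bl} and Alesker \cite{Al}. We do not use any theorem of \cite{OA1,OA2,OA3}.

\subsection{Tools for oscillation}

We pair $g$ with the density of the wave packets of length $s$. For the paraboloid this pairing is essentially concave in $\log s$. For another surface there are errors at every scale. Comparing the surface with paraboloids in successive steps would cost a constant at each step, and so would spoil the power of the logarithm. Three observations avoid this loss.

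First, we give each frequency the Gaussian window of its own osculating paraboloid. This leads to an exact formula (Lemma \ref{monotone}) in which the error that accumulates over scales is \emph{quadratic} in $\om_S$.

Second, the pairing is larger than its slope by a factor $\log R$, so it is not enough to bound the errors by the pairing. However, the errors vanish when the two frequencies coincide. They therefore see only the oscillation of $g$, which we control by the slope itself (Proposition \ref{bootstrap}).

Third, the resulting local estimate (Theorem \ref{local}) involves only $L^2$ averages of $f$ over $R^{-1/2}$-caps, like the norms in \cite{Gu,WW}. On such caps, distant parts of a sparse set are almost orthogonal. This lets us pass from balls to arbitrary sets at the cost of a constant, and replaces the $\e$-removal argument of Tao \cite{Ta}.

\subsection{Outline of the paper and notations}

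Section \ref{sec-pp} collects facts about quaternionic Hessians, and Section \ref{sec-potential} constructs the potential. Section \ref{sec-fourier} sets up the wave packets. The monotonicity formula is in Section \ref{sec-monotone}, and the upper bounds are proved in Section \ref{sec-restriction}. The Appendix gives the lower bounds.

\medskip

\noindent{\bf Notations:} We put $d=n-1$. Thus $2/p_0=d/n$, and $n$ is the exponent dual to $p_0/2$. We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants depend only on $n$ unless we say otherwise. The symbol $\fint$ denotes an average. The class $C^{1,1}$ consists of the functions with bounded second derivatives. The product $a\cdot b$ of complex vectors is bilinear.

\section{Preliminaries in pluripotential theory}\label{sec-pp}

Write $Q=(\bx,\bz)\in\ZR^N\times\ZC^N$ and $\partial=\partial_{\re\bz}-i\partial_{\im\bz}$, so that $\partial_jz_j=2$. For $w=(a,c)\in\ZC^N\times\ZC^N$, consider the constant vector fields
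\begin{equation}\label{V}
V_1=a\cdot\partial_\bx+c\cdot\bar\partial,\qquad V_2=c\cdot\partial_\bx-a\cdot\partial .
\end{equation}

\begin{definition}
The {\bf Hessian} $Hu$ of a real function $u$ is the Hermitian form $Hu(w)=\bar V_1V_1u+\bar V_2V_2u$ on $\ZC^{2N}$. A subharmonic function $u$ is {\bf plurisubharmonic} (psh) if $Hu\ge0$ in the sense of distributions.
\end{definition}

These are the quaternionic psh functions of \cite{Al} that do not depend on one of the four real coordinates of each variable. As usual, the class is closed under sums, maxima, regularized maxima, and upper semicontinuous regularization of locally bounded suprema. Taking $a$ real and $c=0$ shows that a continuous psh function is subharmonic on each $3$-plane $\{Q+(ta,z_0a):t\in\ZR,\ z_0\in\ZC\}$.

Let $J(a,c)=(\bar c,-\bar a)$. A Hermitian form $h$ is {\bf quaternionic} if $h(Jw)=h(w)$. In this case $[h](w,w')=h(w,Jw')$ is a complex $2$-form. With $I(w)=|w|^2$, define the mixed determinant $D$ by
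\[
[h_1]\wedge\dots\wedge[h_N]=D(h_1,\dots,h_N)\,[I]^N,\qquad \det h=D(h,\dots,h).
\]
The form $h$ has an orthonormal eigenbasis made of pairs $w,Jw$. Hence $\det h$ is the product of its eigenvalues, one from each pair. In $D$, we write $h^{(k)}$ for an argument repeated $k$ times. The next lemma is standard; see \cite{Al,WaW}.

\begin{lemma}\label{mixed}
The form $Hu$ is quaternionic, and the following is true.
\begin{enumerate}
\item If all $h_j\ge0$, then $D(h_1,\dots,h_N)\ge0$.
\item If $u_0,\dots,u_N\in C^{1,1}_{\rm loc}$ and $u_0$ has compact support, then
\[
\int u_0\,D(Hu_1,Hu_2,\dots,Hu_N)=\int u_1\,D(Hu_0,Hu_2,\dots,Hu_N).
\]
\item If $\psi$ depends only on the first factor $\ZR\times\ZC$, then $D(H\psi,h^{(N-1)})=N^{-1}(\Delta\psi)\det h'$, where $h'$ is the restriction of $h$ to the other variables.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace the derivatives in \eqref{V} by a real covector. We get linear forms $\lambda_1,\lambda_2$ in $w$ with $\lambda_2=\overline{\lambda_1\circ J}$. For any two linear forms related in this way, $|\lambda_1|^2+|\lambda_2|^2$ is quaternionic, and its $2$-form is $\lambda_1\wedge\lambda_2$.

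Each nonnegative quaternionic form is a sum of forms of this kind. Their $2$-forms have square zero, so the mixed determinant of $N$ of them is $1/N!$ times the determinant of their sum. This gives (1).

We also have $[Hu]=d_1d_2u$, where the constant coefficient operators $d_j=\lambda_j(\nabla)\wedge$ anticommute and have square zero. So every product of forms $[Hu_j]$ is annihilated by $d_1$ and $d_2$. Two integrations by parts give (2) for smooth functions, and mollification gives the general case. For (3), note that $H\psi=(\Delta\psi)(|a_1|^2+|c_1|^2)$.
\end{proof}

\begin{lemma}\label{examples}
Let $r>0$. The functions $-(r^2+|Q|^2)^{-1/2}$ and $\log(r^2+|\bz|^2)$ are psh. The Hessian of the second has $N-1$ pairs of eigenvalues $4(r^2+|\bz|^2)^{-1}$ and one pair $4r^2(r^2+|\bz|^2)^{-2}$.
\end{lemma}

\begin{proof}
For $u=|Q|^2$ we have $Hu=6I$ and
\[
|V_1u|^2+|V_2u|^2=4|a\cdot\bx+c\cdot\bz|^2+4|c\cdot\bx-a\cdot\bar\bz|^2\le4u|w|^2 .
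\]
By the chain rule, the first function has Hessian at least $3r^2(r^2+u)^{-5/2}I$. For a function of $\bz$ alone, $H$ is four times the sum of the Levi forms at $a$ and at $\bar c$. This gives the other claims.
\end{proof}

The next trace inequality is the source of the logarithm in Theorem \ref{main}. Its proof uses the integration by parts of \cite{Bl}.

\begin{lemma}\label{trace}
Let $T\ge R$ be large, and write $q=(x,z)\in\ZR^d\times\ZC^d$. Suppose that $0\le g\in C^{1,1}$ has compact support and that $u=\e|q|^2-g$ is psh for some $\e>0$. Then for each translate $\Sigma$ of $\{|x|\le T,\ |z|\le R^{1/2}\}$,
\[
R^{-d}\int_\Sigma g^{d+1}\lesssim(\log T)^d\int g\det Hu .
\]
\end{lemma}

\begin{proof}
We may center $\Sigma$ at the origin. Let
\[
\psi_1=\log(R+|z|^2)-5\log T,\qquad\psi_2=-10T(\log T)(T^2+|q|^2)^{-1/2}.
\]
Then $\psi_1>\psi_2+1$ on $\Sigma$, and $\psi_2>\psi_1+1$ for $10T\le|q|\le100T$. Let $\psi$ be a regularized maximum of $\psi_1,\psi_2$ for $|q|\le100T$, and let $\psi=\psi_2$ elsewhere. It is smooth and psh, $-10\log T\le\psi\le0$, and $\det H\psi\gtrsim R^{-d}$ on $\Sigma$.

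The chain rule gives $-H(g^{k+1})\le(k+1)g^kHu$. So for $1\le k\le d$, Lemma \ref{mixed} yields
\begin{align*}
\int g^{k+1}D(H\psi^{(k)},Hu^{(d-k)})&=\int\psi\,D\big(H(g^{k+1}),H\psi^{(k-1)},Hu^{(d-k)}\big)\\
&\lesssim(\log T)\int g^kD(H\psi^{(k-1)},Hu^{(d-k+1)}).
\end{align*}
Apply this for $k=d,d-1,\dots,1$.
\end{proof}

\section{A potential attached to a weight}\label{sec-potential}

From now on $\bx=(t,x)\in\ZR\times\ZR^d$ and $\bz=(z_0,z)\in\ZC\times\ZC^d$. We regroup the variables as $Q=(\zeta,q)$, where $\zeta=(t,z_0)\in\ZR^3$ and $q=(x,z)\in\ZR^{3d}$. Let $R$ be large, and put
\[
T=R^{10},\qquad\zeta^*=(T,0).
\]

\begin{proposition}\label{potential}
Let $0\le W\lesssim1$ be a smooth function on $\ZR^n$ supported in $\{|\bx|\lesssim R\}$. Suppose that $W_*=\sum_{|\gamma|\le2}|\partial_\bx^\gamma W|$ satisfies $\|W_*\|_n\lesssim1$. Then there is $0\le g\in C^{1,1}(\ZR^n\times\ZC^n)$ with $Hg\le0$ such that:
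\begin{enumerate}
\item $g(\bx,\bz)\gtrsim(\log R)W(\bx)$ when $|\bz|\le R^{-1}$.
\item $g(Q)\lesssim R(\log R)(R+|Q|)^{-1}$.
\item For each set $\Sigma$ as in Lemma \ref{trace},
\[
R^{-d}\int_\Sigma g(\zeta^*,q)^n\,dq\lesssim T^{-1}(\log R)^d .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi\ge0$ be smooth, supported in $|\bz|\le1/2$, and equal to $1$ for $|\bz|\le1/4$. For $0<\e<1$, put
\[
b=-W(\bx)\chi(\bz)\log(R^{-2}+|\bz|^2)\ge0,\qquad u_0=\e|Q|^2 .
\]
Let $u$ be the largest psh function below $u_0-b$, and let $g_\e=u_0-u\ge b$. Then $g_\e$ obeys (1). It obeys (2) because $u_0-CR(\log R)(R^2+|Q|^2)^{-1/2}$ is a competitor. When $|Q_0|$ is large, the affine function $u_0-\e|Q-Q_0|^2$ is a competitor too. So $g_\e$ has compact support.

\smallskip
\noindent{\bf Step 1: Regularity.} We argue as in \cite{BT}. For a constant $C_b$ independent of $\e$ and every vector $k$, the function $\frac12(u(\cdot+k)+u(\cdot-k))-C_b|k|^2$ is a competitor, so it is at most $u$. Hence $\nabla^2u\le2C_b$. Since $\Delta u\ge0$, all second derivatives of $u$ are bounded uniformly in $\e$.

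We claim that $\det Hu=0$ a.e. on $\{u<u_0-b\}$. Otherwise there is a point $Q_0$ of this set at which $u$ has a second order Taylor polynomial $P$ with $HP>0$. Fix $\gamma>0$ so small that $P-\gamma|Q-Q_0|^2$ is psh. For small $r$, the function $P-\gamma|Q-Q_0|^2+\gamma r^2/2$ is below $u$ near $\partial B(Q_0,r)$, below $u_0-b$ in $B(Q_0,r)$, and above $u$ at $Q_0$. Taking its maximum with $u$ in this ball gives a larger competitor, a contradiction.

\smallskip
\noindent{\bf Step 2: The mass.} On $\{u=u_0-b\}$ we have $Hu=H(u_0-b)$ a.e. There, with $r=R^{-1}+|\bz|$,
\[
0\le Hu\le6\e I+CW_*\big(H\log(R^{-2}+|\bz|^2)+r^{-1}I\big).
\]
By Lemma \ref{examples} and Step 1, for small $\e$,
\begin{equation}\label{mass}
\int_{\supp b}\det Hu\lesssim1+\|W_*\|_n^n\int_{|\bz|\le1}r^{-2(n-1)}(R^{-2}r^{-4}+r^{-1})\,d\bz\lesssim1 .
\end{equation}
Outside $\supp b$, we have $\det Hu\le\det Hu_0$ a.e.

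\smallskip
\noindent{\bf Step 3: The energy at $\zeta^*$.} Let $\psi=-(\gamma^2+|\zeta-\zeta^*|^2)^{-1/2}$ with $\gamma>0$. By Lemma \ref{mixed},
\begin{align*}
\int(-\psi)(\det Hu-\det Hu_0)&=\sum_{k=0}^d\int g_\e\,D(H\psi,Hu^{(k)},Hu_0^{(d-k)})\\
&\ge\frac1n\int\Delta\psi(\zeta)\int g_\e\det H_qu\;dq\,d\zeta,
\end{align*}
where $H_q$ is the Hessian in $q$. Since $|\psi|\lesssim T^{-1}$ on $\supp b$, Step 2 bounds the left side by $CT^{-1}$. Lemma \ref{trace} now gives
\[
\int\Delta\psi(\zeta)\,R^{-d}\int_\Sigma g_\e(\zeta,q)^n\,dq\,d\zeta\lesssim T^{-1}(\log R)^d .
\]
As $\gamma\to0$, $\Delta\psi$ tends to $4\pi$ times the point mass at $\zeta^*$. So $g_\e$ obeys (3). By Step 1, $g_\e$ converges locally uniformly along some sequence $\e\to0$. The limit $g$ obeys (1)--(3), and $Hg\le0$ because $Hg_\e\le6\e I$.
\end{proof}

\section{Preliminaries in Fourier analysis}\label{sec-fourier}

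Let $\e_0<1/100$ be a dimensional constant, to be fixed in Section \ref{sec-restriction}. We consider $\Phi\in C^2(\ZR^d)$ with $\Phi(0)=0$, $\nabla\Phi(0)=0$, $\nabla^2\Phi(0)=I$, and
\begin{equation}\label{normalized}
\|\nabla^2\Phi(\xi)-\nabla^2\Phi(\xi')\|\le\om(|\xi-\xi'|),
\end{equation}
where $\om$ is concave, nondecreasing, and at most $\e_0$. Note that $\om(\lambda r)\le\max(1,\lambda)\om(r)$. We write
\[
v=\nabla\Phi(\xi),\qquad A=\nabla^2\Phi(\xi),\qquad\Omega(N)=\int_{1/N}^1\om(r)^2\frac{dr}r .
\]
The map $\xi\mapsto v$ is a bi-Lipschitz bijection of $\ZR^d$, and $\Omega(N^k)\le k\Omega(N)$ for $k\ge1$. For $f$ supported in $U=[0,1]^d$, let
\[
Ef(t,x)=\int_Ue^{i(x\cdot\xi-t\Phi(\xi))}f(\xi)\,d\xi .
\]

It is enough to prove the upper bounds in Theorems \ref{main} and \ref{main-C2} for these operators. Indeed, cut $S$ into finitely many pieces of size $\rho$. After an affine change of variables, each piece lies on the graph of $-\Phi$ over $U$, where $\Phi$ is normalized at the origin and $\nabla^2\Phi$ has modulus $C_S\om_S(\rho r)$ near $U$. Multiply $\Phi-|\xi|^2/2$ by a cutoff. By the concavity of $\om_S$, we obtain \eqref{normalized} with $\om(r)=C_S\om_S(\rho\min(r,1))$. This is at most $\e_0$ for small $\rho$.

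Let $R$ be a large power of $4$. Partition $U$ into cubes $\theta$ of side $R^{-1/2}$, and define
\[
\|f\|_{(R)}^{p_0}=\sum_\theta|\theta|\Big(\fint_\theta|f|^2\Big)^{p_0/2}.
\]
Then $\|f\|_2\le\|f\|_{(R)}\le\|f\|_{p_0}$. Our local estimate is the following.

\begin{theorem}\label{local}
For every cube $B\subset\ZR^n$ of side $R$,
\[
\int_B|Ef|^{p_0}\lesssim(\log R)\,e^{C\Omega(R)}\|f\|_{(R)}^{p_0}.
\]
\end{theorem}

In the proof, $f$ may take values in any separable Hilbert space.

\subsection{Wave packets}

For $z_0\ne0$, write
\[
z_0=se^{i\vartheta},\qquad\si=\log s,\qquad y=z/z_0-v\in\ZC^d,\qquad Y=s^{1/2}y .
\]
A {\bf window} is a smooth function $F(Y,A)$, defined for real symmetric $A$ with $\|A-I\|<1/10$, all of whose derivatives are $O(e^{-|Y|^2/4})$. Only finitely many windows will occur. Put
\[
\Psi^Ff(Q)=\int_Ue^{i(x\cdot\xi-t\Phi(\xi))}F(Y,A)f(\xi)\,d\xi .
\]
The main window is $\Gamma(Y,A)=\exp(-\frac12\bar Y\cdot A^{-1}Y)$, and we write $\Psi=\Psi^\Gamma$. By Plancherel, for every $\zeta$ with $z_0\neq0$,
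\begin{equation}\label{plancherel}
s^{-d}\int|\Psi^Ff(\zeta,q)|^2dq\lesssim\|f\|_2^2 .
\end{equation}
For a function $G(\zeta,q)$, write $G_a=e^{a\Delta_q}G$. Let $\kappa_a$ be the corresponding heat kernel on $\ZR^{3d}$. For a cube $\tau\subset\ZR^d$, let $\xi_\tau$ be its center and $v_\tau=\nabla\Phi(\xi_\tau)$.

\begin{lemma}\label{domination}
The following is true.
\begin{enumerate}
\item Given a window $F$, $s>0$ and $f$, there is $\tilde f$ with $|\tilde f|\lesssim|f|$ such that $|\Psi^Ff|^2\le(|\Psi\tilde f|^2)_{Cs}$ on $\{|z_0|=s\}$.
\item Let $R\le s\le2R$ and $t_0\in\ZR$. Put $\ell_{x',u}(\zeta)=(x'+(t-t_0)u,\,z_0u)$ for $x',u\in\ZR^d$. There are $\rho_\theta\ge0$ with $\int\rho_\theta\lesssim\int_\theta|f|^2$ such that, for $|z_0|=s$ and $|t-t_0|\le R$,
\[
s^{-d}|\Psi f(\zeta,q)|^2\le\sum_\theta\int\rho_\theta(x')\fint_{B(v_\theta,R^{-1/2})}\kappa_{CR}\big(q-\ell_{x',u}(\zeta)\big)\,du\,dx' .
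\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Partition $\ZR^d$ into cubes $\tau$ of side $s^{-1/2}$, and let $f_\tau=f\Id_\tau$. For $\xi\in\tau$, the vector
\[
\bp(\xi)=\big(s^{1/2}(\xi-\xi_\tau),\ s^{1/2}(v-v_\tau),\ A\big)
\]
lies in a fixed compact set. Let $r_\tau=s^{-1/2}|z-z_0v_\tau|$, so that $\sum_\tau e^{-r_\tau^2/8}\lesssim1$. Take any $q'=(x',z')$ with $|x'-x|\le s^{1/2}$ and $|z'-z_0v_\tau|\le s^{1/2}$.

Divide the kernel of $\Psi^F$ at $(\zeta,q)$ by the kernel of $\Psi$ at $(\zeta,q')$. On $\tau$, the quotient is a smooth function of $\bp$ whose derivatives are all $O(e^{-r_\tau^2/8})$. Cut this function off and expand it in a Fourier series on a fixed torus. For a large fixed $m$ we get
\[
|\Psi^Ff_\tau(\zeta,q)|\lesssim e^{-r_\tau^2/8}\sum_k(1+|k|)^{-2m}|\Psi(e^{ik\cdot\bp}f_\tau)(\zeta,q')| .
\]
Average over $q'$, sum over $\tau$, and apply Cauchy--Schwarz. Since $|q-q'|\le(r_\tau+2)s^{1/2}$, the claim follows with $\tilde f=C\big((1+|k|)^{-m}e^{ik\cdot\bp}f_\tau\big)_{k,\tau}$.

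(2) Use the cubes $\theta$ in place of $\tau$, and add the bounded coordinate
\[
R\big(\Phi(\xi)-\Phi(\xi_\theta)-v_\theta\cdot(\xi-\xi_\theta)\big)
\]
to $\bp$. This time divide by the kernel of $E$ at $(t_0,x')$, where $|x-x'-(t-t_0)v_\theta|\le R^{1/2}$. The same argument gives
\[
|\Psi f(\zeta,q)|^2\lesssim\sum_\theta e^{-r_\theta^2/8}\fint\sum_k(1+|k|)^{-2m}|E(e^{ik\cdot\bp}f_\theta)(t_0,x')|^2dx' .
\]
Let $\rho_\theta(x')$ be a large constant times the sum over $k$. Plancherel bounds its integral. Finally, $|q-\ell_{x',u}(\zeta)|\lesssim(1+r_\theta)R^{1/2}$ whenever $|u-v_\theta|\le R^{-1/2}$.
\end{proof}

\subsection{The deviation from a paraboloid}

Primes will denote evaluation at a second frequency $\xi'$. Put $\de=\xi-\xi'$ and
\begin{equation}\label{alpha-beta}
\alpha=\tfrac12(v+v')\cdot\de-\Phi+\Phi',\qquad\beta=\tfrac12\big(\de-(A')^{-1}(v-v')\big),
\end{equation}
and let $\beta^*(\xi,\xi')=\beta(\xi',\xi)$. All three vanish when $\Phi$ is quadratic. We call $s\alpha$ and the components of $s^{1/2}\beta$ and $s^{1/2}\beta^*$ the {\bf elementary kernels}.

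The Schur norm $\|c\|_*$ of a kernel $c$ on $U\times U$ is the infimum of $\|\mm_1\|_\infty\|\mm_2\|_\infty$ over all factorizations $c(\xi,\xi')=\langle\mm_1(\xi),\mm_2(\xi')\rangle$ through a separable Hilbert space. It is subadditive and submultiplicative. Set
\begin{equation}\label{eta}
\eta(s)=\om(s^{-1/2})\min(1,s^{1/8})+\e_0(s/R)^{1/2}.
\end{equation}

\begin{lemma}\label{schur}
Let $c$ be a product of $j$ elementary kernels, $j\in\{1,2\}$. Then for $a\ge s$,
\[
\|ce^{-a|\de|^2}\|_*\lesssim\eta(s)^j(s/a)^{3/8},\qquad\|c\,(1+s|v-v'|^2)^{-4}\|_*\lesssim\eta(s)^j .
\]
\end{lemma}

\begin{proof}
Let $\pi(\xi)$ be either $\xi$ or $\nabla\Phi(\xi)$. For $r>0$, we have
\[
\gamma_r:=e^{-|\pi-\pi'|^2/r^2}=c_dr^{-d}\int_{\ZR^d}e^{-2|\pi-u|^2/r^2}e^{-2|\pi'-u|^2/r^2}du .
\]
For each $u$, let $\xi_u=\pi^{-1}(u)$, and let $\varphi$ be $\Phi$ minus its second order Taylor polynomial at $\xi_u$. Then
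\[
|\nabla^k\varphi(\xi)|\lesssim\om(r)r^{2-k}(1+|\xi-\xi_u|/r)^3,\qquad k=0,1,2,
\]
and
\begin{align*}
\alpha&=\tfrac12(\nabla\varphi(\xi)+\nabla\varphi(\xi'))\cdot\de-\varphi(\xi)+\varphi(\xi'),\\
2\beta&=(A')^{-1}\big(\nabla^2\varphi(\xi')\de-\nabla\varphi(\xi)+\nabla\varphi(\xi')\big).
\end{align*}
Write $\de=(\xi-\xi_u)-(\xi'-\xi_u)$. Each expression becomes a sum of $O(1)$ products of a function of $\xi$ and a function of $\xi'$. Factoring through $L^2(r^{-d}du)$ gives $\|\alpha\gamma_r\|_*\lesssim\om(r)r^2$ and $\|\beta\gamma_r\|_*\lesssim\om(r)r$. For $r>1$ both norms are $O(\om(1))$, as we see by expanding at the origin and using $\|\gamma_r\|_*=1$.

Thus an elementary kernel $c_1$ satisfies $\|c_1\gamma_r\|_*\lesssim\om(\bar r)(s\bar r^2+s^{1/2}\bar r)$, where $\bar r=\min(r,1)$. Take $r=(bs)^{-1/2}$. If $s\ge1$, use $\bar r\le r$ and $\om(r)\le\max(1,b^{-1/2})\om(s^{-1/2})$. If $s<1$, use $\bar r\le r^{3/4}$ and $\om(\bar r)\le\om(s^{-1/2})$. In both cases,
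\[
\|c_1e^{-bs|\pi-\pi'|^2}\|_*\lesssim\eta(s)\max(b^{-3/8},b^{-3/2}),\qquad b>0 .
\]
For $j=2$, split the Gaussian between the two factors. The first claim follows by taking $b=a/s$. The second follows from $(1+u)^{-4}=\frac16\int_0^\infty b^3e^{-b}e^{-bu}db$.
\end{proof}

\section{A monotonicity formula with a quadratic error}\label{sec-monotone}

Let $\psi_\xi(Q)=e^{i(x\cdot\xi-t\Phi(\xi))}\Gamma(Y,A)$ and $\Pi=\psi_\xi\overline{\psi_{\xi'}}$. For a kernel $k=k(\xi,\xi',Q)$, put
\[
\cq_f[k](Q)=\iint\langle f(\xi),f(\xi')\rangle\,\Pi\,k\;d\xi\,d\xi',
\]
so that $\cq_f[1]=|\Psi f|^2$. The two error kernels are
\begin{equation}\label{errors}
e_1=s\alpha+s\beta\cdot\overline{y'},\qquad e_2=-s\alpha+s\beta^*\cdot y .
\end{equation}
We use the time weight $\varrho(t)=1/\cosh(\e_0t/R)$ and the measure
\[
d\lambda=s^{-d-2}dQ=s^{-d}\,dq\,dt\,d\vartheta\,d\si .
\]

\begin{lemma}\label{monotone}
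Let $G\in C^{1,1}$ be bounded with $HG\le0$. Let $\chi=\varrho(t)\varphi(\si)$, where $0\le\varphi\in C_c^\infty(\ZR)$. Then $\int G\,\cq_f[k_\chi]\,d\lambda\le0$, where
\[
k_\chi=\chi_{\si\si}+s^2\chi_{tt}+\re(e_1+e_2)\chi_\si+is\re(e_1-e_2)\chi_t+\re(e_1e_2)\chi .
\]
\end{lemma}

\begin{proof}
By summing over components, we may take $f$ scalar. Let $\nu=(1,v+y/2)\in\ZC^n$, and define
\[
\cz=z_0\,\nu\cdot\partial,\qquad\cw=\cz-is\bar\nu\cdot\partial_\bx,\qquad\widetilde\cw=\overline\cz-is\nu\cdot\partial_\bx .
\]
For $w_\xi=(z_0\nu,is\bar\nu)$, the fields \eqref{V} are $V_1=(iz_0/s)\widetilde\cw$ and $V_2=-\cw$. At each point, evaluate $HG$ on the vector $\int f\psi_\xi w_\xi\,d\xi$. This gives
\begin{equation}\label{positivity}
\cq_f\Big[\nabla^2G(\cw,\overline{\cw'})+\nabla^2G(\widetilde\cw,\overline{\widetilde\cw'})\Big]\le0\quad\text{a.e.},
\end{equation}
where $\nabla^2G$ is extended as a complex bilinear form. We will integrate \eqref{positivity} against $\chi\,d\lambda$.

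The field $\cz=z_0\partial_0+\frac12(z+z_0v)\cdot\partial_z$ has holomorphic coefficients and Euclidean divergence $d+2$. It satisfies
\[
\cz s=s,\qquad\cz y=\cz y'=-y,\qquad\cz\bar y=\cz\overline{y'}=0 .
\]
So $\cw$ and $\overline{\cw'}$ are divergence free with respect to $\lambda$. Since $y'-y=v-v'$, we have $\cz(s\nu')=s(1,\frac12(v+v'))$. Therefore
\[
\nabla^2G(\cw,\overline{\cw'})=\cw\,\overline{\cw'}G-is\cy G,\qquad\cy=\partial_t+\tfrac12(v+v')\cdot\partial_x .
\]
The transpose of this operator, applied to $\chi\Pi$, is
\begin{equation}\label{transpose}
\overline{\cw'}\cw(\chi\Pi)+is\cy(\chi\Pi).
\end{equation}

To compute it, note that $\cz(s\bar y\cdot A^{-1}y)=0$, while
\[
\cz\big(s\overline{y'}\cdot(A')^{-1}y'\big)=s\overline{y'}\cdot(A')^{-1}(v-v').
\]
Also $\bar\nu=(1,\frac12(v+v')+\frac12\overline{y'})$, so $-is\bar\nu\cdot\partial_\bx\Pi=s(\alpha+\frac12\overline{y'}\cdot\de)\Pi$. Combining these, and then exchanging $\xi$ and $\xi'$, we find
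\[
\cw\Pi=e_1\Pi,\qquad\overline{\cw'}\Pi=e_2\Pi .
\]
Moreover, since $\overline{\cw'}(s\overline{y'})=0$,
\begin{equation}\label{cancel}
\overline{\cw'}e_1=s\alpha,\qquad is\cy\Pi=-s\alpha\Pi .
\end{equation}
These two terms cancel in \eqref{transpose}, which is why the last term of $k_\chi$ is quadratic. Finally,
\[
\cw\chi=\chi_\si-is\chi_t,\qquad\overline{\cw'}\chi=\chi_\si+is\chi_t,\qquad\overline{\cw'}\cw\chi+is\cy\chi=\chi_{\si\si}+s^2\chi_{tt}.
\]
Thus \eqref{transpose} equals
\[
\Pi\big(\chi_{\si\si}+s^2\chi_{tt}+(e_1+e_2)\chi_\si+is(e_1-e_2)\chi_t+e_1e_2\chi\big).
\]
The reflection $\bz\mapsto\bar\bz$ preserves $\Pi$, $\chi$ and $\lambda$. It exchanges $\cw$ with $\widetilde\cw$ and conjugates $e_1,e_2$. So the two terms of \eqref{positivity} together give $2\Pi k_\chi$.

To justify the integration by parts, insert a cutoff in $(t,q)$. Every expression $\cq_f[k]$ that occurs is a finite sum of products of two functions of the form $\Psi^F(mf)$ with $m$ bounded. By \eqref{plancherel}, the decay of $\varrho$, and the boundedness of $G,\nabla G,\nabla^2G$, the cutoff can be removed.
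\end{proof}

Now fix $W$ and $g$ as in Proposition \ref{potential}. Let $\cg$ be the set of convolutions of $g$ with probability measures in the variable $q$. Each $G\in\cg$ satisfies the hypotheses of Lemma \ref{monotone}. Also $G_a\in\cg$ and $0\le G_a\le G$, because $\Delta_qG\le0$. For any $G\ge0$, define
\[
\langle G\rangle_{s,f}=s^{-d}\int_{|z_0|=s}\varrho\,G\,|\Psi f|^2\,dq\,dt\,d\vartheta,\qquad[G]_s=\sup_{\|f\|_{(R)}\le1}\langle G\rangle_{s,f}.
\]
By \eqref{plancherel}, $[G]_s$ is bounded uniformly in $s>0$ and $G\in\cg$, by a quantity depending on $R$ and $\e_0$. At the top scale there is a much better bound.

\begin{lemma}\label{top}
For $G\in\cg$ and $R\le s\le2R$, we have $[G]_s\le\Lambda$, where $\Lambda=C(\e_0)(\log R)^{d/n}$.
\end{lemma}

\begin{proof}
We may assume that $G(\zeta,q)=g(\zeta,q+q^*)$ with $q^*=(x^*,z^*)$, and that $\|f\|_{(R)}\le1$. By Proposition \ref{potential}(2) and \eqref{plancherel}, the times $|t|\ge R^2$ contribute $O_{\e_0}(1)$. Since $\sum_{t_0\in R\ZZ}\varrho(t_0)\lesssim\e_0^{-1}$, it suffices to bound the unweighted integral over $|t-t_0|\le R$, for each $|t_0|\le R^2$.

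By Lemma \ref{domination}(2), this integral is at most
\begin{equation}\label{rays}
\sum_\theta\int\rho_\theta(x')\fint_{B(v_\theta,R^{-1/2})}\Big(\int_{|t-t_0|\le R}\int_0^{2\pi}\gamma_{x',u}(t,se^{i\vartheta})\,d\vartheta\,dt\Big)du\,dx',
\end{equation}
where $\gamma_{x',u}(\zeta)=G_{CR}(\zeta,\ell_{x',u}(\zeta))$. If $|x'+x^*|>R^4$, Proposition \ref{potential}(2) shows that the inner integral is $O(1)$. So assume $|x'+x^*|\le R^4$.

The function $\gamma_{x',u}$ is nonnegative and superharmonic on $\ZR^3$. Hence it is a nonnegative constant plus the Newtonian potential of a positive measure. For every $\zeta'\in\ZR^3$,
\[
\int_{|t-t_0|\le R}\int_0^{2\pi}\frac{d\vartheta\,dt}{|(t,se^{i\vartheta})-\zeta'|}\lesssim\frac R{R+|\zeta'-(t_0,0)|}\lesssim\frac T{|\zeta^*-\zeta'|}.
\]
So the inner integral in \eqref{rays} is $\lesssim T\gamma_{x',u}(\zeta^*)$. Since $x'+x^*+(T-t_0)u=Tu+O(R^4)$,
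\[
\fint\gamma_{x',u}(\zeta^*)\,du\lesssim b_\theta:=\fint_{B(Tv_\theta,\,2TR^{-1/2})}g_{CR}(\zeta^*,x,z^*)\,dx .
\]
These balls have bounded overlap and lie in $\{|x|\lesssim T\}$. By Jensen's inequality and Proposition \ref{potential}(3),
\[
\sum_\theta|\theta|\,b_\theta^n\lesssim T^{-d}\int_{|x|\lesssim T}(g^n)_{CR}(\zeta^*,x,z^*)\,dx\lesssim T^{-n}(\log R)^d .
\]
By H\"older's inequality, \eqref{rays} is $\lesssim1+T\sum_\theta b_\theta\int_\theta|f|^2\lesssim(\log R)^{d/n}$.
\end{proof}

\section{The restriction estimates}\label{sec-restriction}

\subsection{Absorbing the errors}

We will choose large dimensional constants $L$ and $C_0$, in this order, and set $\e_0=1/C_0$. Until this choice is made, implicit constants do not depend on $L$ or $C_0$. For $0\le s\le2R$, let
\[
M(s)=\exp\Big(C_0\int_s^{2R}\eta(r)^2\frac{dr}r\Big).
\]
Since $\eta\le3\e_0$ on this range and $9C_0\e_0^2\le1/8$, we have
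\begin{equation}\label{M}
\int_s^{2R}\eta^2M\,\frac{dr}r\le\e_0M(s),\qquad M(r)\le M(s)\max\big(1,(s/r)^{1/8}\big).
\end{equation}

\begin{proposition}\label{bootstrap}
For a suitable $C_0$, all $G\in\cg$ and all $0<s\le R$,
\[
[G]_s\lesssim\Lambda M(s)\log(2R/s).
\]
\end{proposition}

\begin{proof}
Let $K$ be the least constant such that, for all $G\in\cg$, $0<s\le2R$ and $s\le a\le4R$,
\begin{equation}\label{K}
[G-G_a]_s\le KM(s)(a/s)^{1/8},\qquad[G]_s\le KM(s)(4R/s)^{1/8}.
\end{equation}
It is finite. The second inequality shows that the first also holds for $a>4R$. Our aim is to prove $K\lesssim\Lambda$. Fix $f$ with $\|f\|_{(R)}\le1$.

\medskip
\noindent{\bf Step 1: The errors are controlled by $K$.} Define
\[
\ce_s(G;k)=s^{-d}\int_{|z_0|=s}\varrho\,\Big|\int G\,\cq_f[k]\,dq\Big|\,dt\,d\vartheta .
\]
Let $k=c(\xi,\xi')P(Y,Y')$, where $P$ is a fixed polynomial in the real coordinates of $Y,Y'$. If $P$ is a monomial and $c=\langle\mm_1,\mm_2\rangle$, then $\cq_f[k]=\langle\Psi^{F_1}(\mm_1\otimes f),\Psi^{F_2}(\mm_2\otimes f)\rangle$ for two windows $F_1,F_2$. So Cauchy--Schwarz and Lemma \ref{domination}(1) give, for every $G\ge0$,
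\begin{equation}\label{CS}
\ce_s(G;cP)\lesssim\|c\|_*\,[G_{Cs}]_s .
\end{equation}
Since $\Pi k$ depends on $x$ only through $e^{ix\cdot\de}$, we also have
\begin{equation}\label{heat}
\ce_s(e^{a\Delta_x}G;k)=\ce_s(G;e^{-a|\de|^2}k).
\end{equation}

Let $c$ be a product of $j\in\{1,2\}$ elementary kernels. We claim that for $G\in\cg$, $0<s\le2R$ and $0\le a\le4R$,
\begin{equation}\label{error-bound}
\ce_s(G_a;cP)\lesssim\eta(s)^jKM(s)\min\big(1,(s/a)^{1/4}\big).
\end{equation}
Suppose first that $a\ge s$. Let $a_l=2^la$, choose $m$ with $4R\le a_m<8R$, and let $G^l=e^{a_l\Delta_z}G\in\cg$. Then
\[
G_a=\sum_{0\le l<m}e^{a_l\Delta_x}(G^l-G^l_{a_l})+e^{a_m\Delta_x}G^m .
\]
By \eqref{heat}, \eqref{CS}, Lemma \ref{schur} and \eqref{K}, the term with index $l\le m$ contributes
\[
\lesssim\eta(s)^j(s/a_l)^{3/8}\cdot KM(s)(a_l/s)^{1/8}.
\]
Summing over $l$ gives \eqref{error-bound}.

If $a<s$, we may rename $G_a$ as $G$ and write $G=(G-G_s)+G_s$. The second term has just been treated. For the first, use $s|v-v'|^2=|Y-Y'|^2$ to write
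\[
cP=c\,(1+s|v-v'|^2)^{-4}\cdot(1+|Y-Y'|^2)^4P,
\]
and apply \eqref{CS}, Lemma \ref{schur} and \eqref{K}. This proves \eqref{error-bound}.

\medskip
\noindent{\bf Step 2: Bounds for the slope.} For $G\in\cg$ and $0\le a\le4R$, let $\cb_a(\si)=\langle G_a\rangle_{s,f}$. This is a bounded continuous function of $\si$. By Lemma \ref{monotone},
\[
\cb_a''-P_1'+P_0\le0
\]
in the sense of distributions. Here primes denote derivatives in $\si$. The real functions $P_1$ and $P_0$ are obtained from $\cb_a$ by replacing $\cq_f[1]$ with $\cq_f[k]$, where, respectively,
\[
k=\re(e_1+e_2),\qquad k=\re(e_1e_2)+is\frac{\varrho_t}\varrho\re(e_1-e_2)+s^2\frac{\varrho_{tt}}\varrho .
\]
We have $s|\varrho_t/\varrho|\lesssim\eta(s)$ and $s^2|\varrho_{tt}/\varrho|\lesssim\eta(s)^2s/R$ for $s\le2R$. Apply \eqref{error-bound} to the terms containing $e_1,e_2$, and the second part of \eqref{K} to the last term. For $s\le2R$ this gives
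\begin{equation}\label{P}
|P_1|\lesssim\eta(s)KM(s),\qquad|P_0|\lesssim\eta(s)^2KM(s)\min\big(1,(s/a)^{1/4}\big).
\end{equation}
In particular, as $\si\to-\infty$, $P_1$ tends to zero and $P_0$ is integrable. The function
\[
\mathcal H=-\cb_a'+P_1-\int_{-\infty}^\si P_0
\]
is nondecreasing. Its limit at $-\infty$ is zero, since $\cb_a$ is bounded. Hence $\mathcal H\ge0$.

First take $a=0$ and $s\le R$. Compare $\mathcal H(\si)$ with the average of $\mathcal H$ over $[\log R,\log2R]$. On that interval, the average of $-\cb_0'$ is at most $\Lambda/\log2$, by Lemma \ref{top}. Using \eqref{P} and \eqref{M}, we obtain
\begin{equation}\label{upper-slope}
-\cb_0'(\si)\le C\big(\Lambda+\e_0KM(s)\big)\qquad\text{for a.e. }\si\le\log R .
\end{equation}
Next let $s\le a\le4R$ and $s\le r\le\min(La,R)$. From $\mathcal H\ge0$, \eqref{P} and \eqref{M}, for a.e. such $r$,
\begin{equation}\label{lower-slope}
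\begin{aligned}
\cb_a'(\log r)&\le C\e_0KM(s)\Big(1+\int_0^{La}\min\big(1,(u/a)^{1/8}\big)\frac{du}u\Big)\\
&\le C\e_0KM(s)\log L .
\end{aligned}
\end{equation}

\medskip
\noindent{\bf Step 3: Smoothing below the width of a packet.} We claim that
\begin{equation}\label{small-a}
[G-G_a]_s\lesssim(a/s)KM(s),\qquad G\in\cg,\quad a\le s\le2R .
\end{equation}
Let $h=-\Delta_qG\ge0$, so that $G-G_a=\int_0^ah_b\,db$. By Lemma \ref{domination}(1), $[h_b]_s\lesssim[h_{b+Cs}]_s$, where we may take $C\ge1$. The heat kernels obey $\kappa_{b_1}\lesssim\kappa_{b_2}$ for $b_1\le b_2\le3b_1$. So for $b\le s$,
\[
s\,h_{b+Cs}\lesssim\int_{2Cs}^{3Cs}h_u\,du\le G-G_{3Cs}.
\]
Now \eqref{K} gives \eqref{small-a}.

\medskip
\noindent{\bf Step 4: Closing the estimate.} For $R\le s\le2R$, Lemma \ref{top} gives \eqref{K} with $\Lambda$ in place of $K$. Let $s\le R$. Integrating \eqref{upper-slope}, we get
\begin{equation}\label{value}
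[G]_s\le\Lambda+C\big(\Lambda+\e_0KM(s)\big)\log(R/s).
\end{equation}
For $s\le a\le4R$, put $s_1=\min(La,R)$. Integrating \eqref{upper-slope} and \eqref{lower-slope} from $\log s$ to $\log s_1$ gives
\[
[G-G_a]_s\le[G-G_a]_{s_1}+C\big(\Lambda+\e_0KM(s)\log L\big)\log(La/s).
\]
If $s_1=R$, the first term on the right is at most $\Lambda$. If $s_1=La$, it is $\lesssim KM(s)/L$ by \eqref{small-a}. Also $\log(La/s)\lesssim(\log L)(a/s)^{1/8}$. By the minimality of $K$,
\[
K\le C\Lambda\log L+C\big(L^{-1}+\e_0(\log L)^2\big)K .
\]
Choose $L$, and then $C_0=1/\e_0$, so that the last term is at most $K/2$. Then $K\lesssim\Lambda$, and \eqref{value} proves the proposition.
\end{proof}

\subsection{The estimate on a cube}

\begin{proof}[Proof of Theorem \ref{local}]
After modulating $f$, we may center $B$ at the origin. Let $\square$ range over the unit lattice cubes that meet $B$. By Sobolev embedding,
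\[
\|Ef\|_{L^{p_0}(\square)}^2\lesssim\sum_{|\gamma|\le n}\int_\square|\partial_\bx^\gamma Ef|^2 .
\]
Each derivative of $Ef$ is the extension of a bounded multiple of $f$. By the duality of $\ell^{p_0/2}$ and $\ell^n$, it therefore suffices to prove
\begin{equation}\label{weighted}
\int W|Ef|^2\lesssim(\log R)^{d/n}e^{C\Omega(R)}\qquad\text{when }\|f\|_{(R)}\le1 .
\end{equation}
Here $W=\sum c_\square\phi_\square$, where $c_\square\ge0$, $\sum c_\square^n=1$, and the $\phi_\square\ge\Id_\square$ are translates of a fixed bump function. This weight obeys the hypotheses of Proposition \ref{potential}. Let $g$ be its potential.

Take $s=R^{-4}$ and a window $F$ equal to $1$ for $|Y|\le2$. If $|z_0|=s$ and $|z|\le s^{1/2}$, then $\Psi^Ff=Ef$ and $|\bz|\le R^{-1}$. By Proposition \ref{potential}(1), Lemma \ref{domination}(1) and Proposition \ref{bootstrap},
\begin{align*}
(\log R)\int W|Ef|^2&\lesssim s^{-d}\int_{|z_0|=s}\varrho\,g\,|\Psi^Ff|^2dq\,dt\,d\vartheta\\
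&\lesssim[g_{Cs}]_s\lesssim\Lambda M(0)\log R .
\end{align*}
Finally, \eqref{eta} gives $M(0)\lesssim e^{C\Omega(R)}$. This proves \eqref{weighted}.
\end{proof}

\subsection{Arbitrary sets}

We need the following elementary estimate:
\begin{equation}\label{vdc}
\sum_\theta|E\Id_\theta(\bx)|\lesssim R^{-1/8}\qquad\text{for }|\bx|\ge R^{7/8}.
\end{equation}
To see this, note that the gradient $x-tv$ of the phase has size $\gtrsim|\bx|R^{-1/4}$ on $U$, outside one ball of radius $R^{-1/4}$. The cubes $\theta$ that meet this ball have total measure $O(R^{-1/4})$. On any other cube the gradient varies by $O(|\bx|R^{-1/2})$, so one of its components has size $\gtrsim R^{5/8}$ throughout. By convexity, that component is monotone in the corresponding variable. Van der Corput's lemma gives $|E\Id_\theta(\bx)|\lesssim R^{1/2-5/8}|\theta|$, and \eqref{vdc} follows.

\begin{proposition}\label{sparse}
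If $X$ is a union of at most $N$ unit lattice cubes, $N\ge2$, then
\[
\int_X|Ef|^{p_0}\lesssim(\log N)\,e^{C\Omega(N)}\|f\|_{p_0}^{p_0}.
\]
\end{proposition}

\begin{proof}
Choose a large power of $4$ with $(10N)^8\le R\lesssim N^8$. Since $N(2R^{7/8}+1)<R$, we can translate the grid of cubes $B$ of side $R$, one coordinate at a time, so that $X$ has distance at least $R^{7/8}$ from all their faces.

Let $r=p_0'<2$. Take $c$ supported in $X$ with $\|c\|_r=1$, and put $c_B=c\Id_B$. Write $\mathcal A^{p_0}=C(\log R)e^{C\Omega(R)}$. The dual form of Theorem \ref{local} is
\[
\sum_\theta|\theta|\Big(\fint_\theta|E^*c_B|^2\Big)^{r/2}\le\mathcal A^r\|c_B\|_r^r .
\]
Expand the square to get $\fint_\theta|E^*c|^2\le\sum_B\fint_\theta|E^*c_B|^2+\epsilon_\theta$, where $\epsilon_\theta$ is the absolute value of the sum of the cross terms. Points of $X$ in different cubes $B$ are at least $R^{7/8}$ apart. So \eqref{vdc} gives
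\[
\sum_\theta|\theta|\,\epsilon_\theta\lesssim R^{-1/8}\|c\|_1^2\le R^{-1/8}N\le1 .
\]
Since $r/2<1$,
\[
\|E^*c\|_{L^r(U)}^r\le\sum_\theta|\theta|\Big(\fint_\theta|E^*c|^2\Big)^{r/2}\le\mathcal A^r\sum_B\|c_B\|_r^r+\Big(\sum_\theta|\theta|\epsilon_\theta\Big)^{r/2}\lesssim\mathcal A^r .
\]
Dualize, and use $\log R\lesssim\log N$ and $\Omega(R)\lesssim\Omega(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-C2} and of the upper bounds in Theorem \ref{main}]
By Section \ref{sec-fourier}, it suffices to treat $E$. Let $\|f\|_{p_0}=1$, so that $|Ef|\le1$ and $\|f\|_2\le1$.

Suppose that $|Ef(\bx_j)|>\mu$ at points $\bx_1,\dots,\bx_m$ in distinct unit lattice cubes. By \eqref{vdc} with $R\sim|\bx|^{8/7}$, we have $|E\Id_U(\bx)|\lesssim(1+|\bx|)^{-1/7}$. By Cauchy--Schwarz,
\[
(m\mu)^2\le\sum_{j,k}|E\Id_U(\bx_j-\bx_k)|\lesssim m^{2-\frac1{7n}} .
\]
Thus $\{|Ef|>\mu\}$ meets $O(\mu^{-14n})$ unit lattice cubes. Proposition \ref{sparse} gives
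\begin{equation}\label{level}
\int_{|Ef|>\mu}|Ef|^{p_0}\lesssim\log(2/\mu)\,e^{C\Omega(2/\mu)},\qquad0<\mu\le1 .
\end{equation}

If $|X|\le N$, take $\mu=1/N$. The part of $X$ on which $|Ef|\le\mu$ contributes at most $1$. This proves \eqref{C2-esti}, and hence \eqref{main-esti}.

For $p=p_0+\e$, \eqref{level} yields
\[
\int|Ef|^p=\e\int_0^1\mu^{\e-1}\int_{|Ef|>\mu}|Ef|^{p_0}\,d\mu\lesssim\e\int_0^1\mu^{\e-1}\log(2/\mu)\,e^{C\Omega(2/\mu)}d\mu .
\]
Since $\om(r)\to0$ as $r\to0$, we have $\Omega(N)=o(\log N)$, and the last integral is finite. This completes the proof of Theorem \ref{main-C2}. If $S$ is square Dini, then $\Omega$ is bounded, and the right side is $O_S(1/\e)$ for $\e\le1$. As $\e^{-1/p}\sim\e^{-1/p_0}$, we obtain the upper bounds in \eqref{two-sided}.
\end{proof}

\section{Appendix}

\subsection{The lower bounds in Theorem \ref{main}}

The usual example works for every $C^2$ surface, without stationary phase. Work in a graph patch of $S$, and let $f$ be a fixed nonzero smooth function with compact support in the parameter domain. By Plancherel, $\|Ef(t,\cdot)\|_2$ is a positive constant, and
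\[
\big\||x|\,Ef(t,x)\big\|_{L^2_x}\sim\|\nabla(e^{-it\Phi}f)\|_2\lesssim_S1+|t| .
\]
So for $t\ge1$, at least half of the $L^2$ mass lies in $\{|x|\le C_St\}$. By H\"older's inequality, for $p_0\le p\le p_0+1$,
\[
\int_{|x|\le C_St}|Ef(t,x)|^pdx\gtrsim_St^{-d(p/2-1)}=t^{-1-d(p-p_0)/2}.
\]
Integrating in $t$ gives $\int_{B_R}|Ef|^{p_0}\gtrsim_S\log R$ and $\int_{\ZR^n}|Ef|^p\gtrsim_S(p-p_0)^{-1}$. These are the lower bounds in \eqref{two-sided}.

\end{document}
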